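\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Nab}{\overline{\nabla}}
\newcommand{\oR}{\overline{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Generalized Lagrangian mean curvature flow and the Weyl problem]{Global convergence of generalized Lagrangian mean curvature flow for graphs and the Weyl problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
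In this paper, we study the generalized Lagrangian mean curvature flow in a product of two closed surfaces with arbitrary metrics of equal area. We prove that the flow starting from the graph of any area-preserving diffeomorphism exists for all time and subconverges smoothly to an $f$-minimal graph. No smallness, symmetry or curvature assumption is made. As a consequence, every product K\"ahler form in the first Chern class of $\mathbb{C}P^1\times\mathbb{C}P^1$ admits at least four embedded $f$-minimal Lagrangian spheres, one of which is Hamiltonian $f$-stable. These spheres solve a version of Weyl's isometric embedding problem for a pair of positively curved metrics. When one metric is round, the flow converges exponentially fast to the Gauss map of the isometric embedding of the other. This gives a parabolic solution of the classical Weyl problem and an intrinsic minimum principle for the total mean curvature of a convex surface.
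\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega,J)$ be a K\"ahler manifold of complex dimension $n$. A basic problem on Lagrangian submanifolds of $M$ is to deform a given one into a canonical one. If $M$ is K\"ahler--Einstein, the natural candidates are the minimal Lagrangians. When the Einstein constant is positive they are in general unstable, and Oh \cite{Oh} proposed to test their stability against Hamiltonian deformations only.

The mean curvature flow keeps a submanifold of a K\"ahler--Einstein manifold Lagrangian, so it offers a way to carry out such a deformation. However, Neves \cite{Nev} showed that singularities can occur even in the Hamiltonian isotopy class of a special Lagrangian. Convergence is known near a Hamiltonian stable minimal Lagrangian by the work of Li \cite{Li}. One of the few results for large initial data is due to Wang \cite{W1,W2}; see also Smoczyk \cite{Smo}. It says that the flow converges for the graph of any area-preserving diffeomorphism between two closed surfaces of the same constant curvature.

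Behrndt \cite{Beh} removed the Einstein condition by introducing a weight; see also \cite{SW}. If the Ricci form satisfies $\rho=C\omega+n\,dd^cf$, as it does for every K\"ahler form in $2\pi c_1(M)$ on a Fano manifold, then the flow
\begin{align}\label{glmcf}
\frac{\p F}{\p t}=K:=H-n(\Nab f)^\perp
\end{align}
preserves the Lagrangian condition. It is called the \emph{generalized Lagrangian mean curvature flow} (GLMCF). It decreases the weighted volume $\Vol_f(L)=\int_Le^{nf}d\mu$, and its stationary points are called \emph{$f$-minimal}. Kajigaya and Kunikawa \cite{KK} developed the theory of Hamiltonian stability for $\Vol_f$. They asked whether the GLMCF of a Lagrangian with exact generalized mean curvature form converges to an $f$-minimal and Hamiltonian $f$-stable one, and they proved convergence under smallness and stability assumptions. Recently, Fujihara, Kajigaya and Wood \cite{FKW} treated large initial data of cohomogeneity one. To our knowledge, no convergence theorem for large data without symmetry has been available in a Fano manifold with non-constant $f$.

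We now describe our results. Let $\Sigma_1,\Sigma_2$ be closed oriented surfaces of the same genus, with \emph{arbitrary} Riemannian metrics of the same area. Their product satisfies Behrndt's condition, and it is Fano when the surfaces are spheres. Our main theorem is the following (Theorem \ref{main}):
\begin{quote}
\emph{The GLMCF starting from the graph of any area-preserving diffeomorphism $\Sigma_1\to\Sigma_2$ exists for all time, stays in a $C^\infty$-compact set of such graphs, and accumulates only at $f$-minimal graphs.}
\end{quote}
In the Fano case we deduce that the $f$-minimal graphs form a compact set with at least four elements, and that one of them is Hamiltonian $f$-stable (Theorem \ref{four}). In complex dimension one, an $f$-minimal curve in a Fano manifold is a closed geodesic of a positively curved sphere. So this is a Lagrangian counterpart of the theorem of the three closed geodesics.

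These results have a meaning in classical surface theory. The \emph{Weyl problem}, solved by Nirenberg \cite{Nir} and Pogorelov \cite{Pog}, asks for an isometric embedding of a positively curved sphere $(S^2,\hat g_1)$ into $\R^3$. In terms of the Gauss map $\varphi$ and the shape operator $b$, one has to solve
\begin{align}\label{weyl}
\varphi^*\hat g_2=\hat g_1(b\,\cdot,b\,\cdot),\qquad b=b^*>0,\qquad d^{\nabla}b=0,
\end{align}
where $\hat g_2$ is the round metric. It turns out that \eqref{weyl} is the equation of an $f$-minimal graph. We conclude that \eqref{weyl} has at least four solutions for \emph{any two} positively curved metrics $\hat g_1,\hat g_2$ (Corollary \ref{twometric}). When $\hat g_2$ is round, we show that the flow from every initial graph converges exponentially fast to the Gauss map of an isometric embedding, and that the limit is Hamiltonian $f$-stable (Theorem \ref{exp} and Corollary \ref{weylflow}). This answers the question of \cite{KK} affirmatively for these data. It also gives the formula
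\begin{align}\label{total}
\int_\Sigma(k_1+k_2)\,dA=\min_{\varphi}\int_\Sigma\big(s_1(d\varphi)+s_2(d\varphi)\big)\,dA
\end{align}
for a closed surface $\Sigma\subset\R^3$ with principal curvatures $k_1,k_2>0$. Here $s_1,s_2$ are the singular values, and $\varphi$ runs over the diffeomorphisms onto the unit sphere that pull back its area form to $k_1k_2\,dA$.

The functional on the right of \eqref{total} was introduced by Trapani and Valli \cite{TV}. By minimizing it, they solved \eqref{weyl} for two \emph{negatively} curved metrics, and Smith \cite{Smi} used their theorem for the Weyl problem in Minkowski space. Their method does not apply on the sphere, where conformal dilations show that the infimum over all diffeomorphisms is zero. The flow finds the solutions because it stays among area-preserving maps.

Our proof of long-time existence follows the strategy of Wang \cite{W1}. The new difficulty is the behavior as $t\to\infty$. For round spheres, Wang's maximum principle forces the maps to approach an isometry. For general metrics the corresponding term has no sign, and one only gets a gradient bound that grows exponentially in time. We show instead that the curvature of a Lagrangian graph cannot concentrate when $\int|K|^2$ is small, however large the gradient is. The gradient bound is recovered afterwards. The product structure and the graph condition are both used in an essential way, and we make no claim about other K\"ahler metrics or other initial data. For two non-round spheres we do not prove that the limit is unique, unless it is isolated.

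In Section 2, we describe $f$-minimal graphs and derive the basic identities. Section 3 deals with Gauss maps of convex surfaces and their stability. In Section 4, we prove long-time existence, and Section 5 contains the estimates that are uniform in time. The convergence theorems and their consequences are proved in Sections 6 and 7.

\section{Lagrangian graphs for weighted measure}
In this section, we fix the notation and study a single Lagrangian graph.

\subsection{Weight function}\label{weight}
Let $(\Sigma_a,g_a)$, $a=1,2$, be smooth closed connected oriented surfaces with the same Euler characteristic $\chi$ and the same area $A$. Denote their area forms, complex structures and Gauss curvatures by $\omega_a$, $J_a$ and $\kappa_a$. On $M=\Sigma_1\times\Sigma_2$ we put
\begin{align*}
g=g_1+g_2,\qquad J=(J_1,-J_2),\qquad \omega=\omega_1-\omega_2,\qquad \omega'=\omega_1+\omega_2 .
\end{align*}
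Set $C=2\pi\chi/A$. By the Gauss--Bonnet theorem, there are $w_a\in C^\infty(\Sigma_a)$ with
\begin{align}\label{wa}
\Delta w_a=\kappa_a-C .
\end{align}
Put $w=w_1+w_2$ and $f=w/2$. Then $\rho=\kappa_1\omega_1-\kappa_2\omega_2=C\omega+2\,dd^cf$. On a Lagrangian surface $L\subset M$ we have
\begin{align*}
d\mu_f=e^wd\mu,\qquad K=H-(\Nab w)^\perp,\qquad \Delta_f=\Delta+\langle\nabla w,\nabla\,\cdot\,\rangle .
\end{align*}
We write $\alpha_K=(i_K\omega)|_L$, which is a closed form, and $\delta_f$ for the adjoint of $d$ with respect to $d\mu_f$. An $f$-minimal $L$ is \emph{Hamiltonian $f$-stable} if the second variation of $\Vol_f$ is nonnegative for Hamiltonian deformations. By \cite[Section 2.3]{KK}, this holds exactly when the first positive eigenvalue of $-\Delta_f$ satisfies $\lambda_1\ge C$.

We also use the metrics $\hat g_a=e^{2w_a}g_a$, with area forms $d\hat A_a$. By \eqref{wa}, their curvatures are $\hat\kappa_a=Ce^{-2w_a}$. Conversely, any two positively curved metrics $\hat g_a$ on $S^2$ arise in this way, with
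\begin{align}\label{dictionary}
g_a=\hat\kappa_a\hat g_a,\qquad w_a=-\tfrac12\log\hat\kappa_a,\qquad C=1 .
\end{align}

Let $\cS$ be the space of diffeomorphisms $\varphi:\Sigma_1\to\Sigma_2$ with $\varphi^*\omega_2=\omega_1$, with the $C^\infty$ topology. It is non-empty by Moser's theorem. For $\varphi\in\cS$, the graph $L_\varphi$, oriented by $\Sigma_1$, is Lagrangian, and we call it a \emph{Lagrangian graph}. We write $V(\varphi)=\Vol_f(L_\varphi)$ and
\begin{align*}
\cM=\{\varphi\in\cS : L_\varphi \text{ is $f$-minimal}\}.
\end{align*}
We fix an isometric embedding $M\subset\R^N$. The letter $c$ denotes positive constants that depend only on $(M,g,w)$ and this embedding.

\subsection{$f$-minimal graphs and Codazzi tensors}
For an orientation-preserving diffeomorphism $\varphi$, let $d\varphi=R\circ b$ be the polar decomposition with respect to $\hat g_1$ and $\hat g_2$. Thus $b$ is positive and self-adjoint, and $R:T\Sigma_1\to\varphi^*T\Sigma_2$ is an oriented isometry. Put
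\begin{align*}
\cE(\varphi)=\int_{\Sigma_1}\tr b\;d\hat A_1 .
\end{align*}
The description of the critical points of $\cE$ below goes back to \cite{TV}. The comparison with $\Vol_f$ is an instance of the relation between volume and $J$-volume; see \cite{LP}.

\begin{proposition}\label{codazzi}
For $\varphi\in\cS$ we have $d\mu_f=\tr b\;d\hat A_1$, and hence $V(\varphi)=\cE(\varphi)$. Moreover, the following are equivalent, where $\nabla$ refers to $\hat g_1$ and $\hat g_2$:
\begin{align*}
{\rm (1)}\ \varphi\in\cM,\qquad {\rm (2)}\ \nabla R=0,\qquad {\rm (3)}\ d^\nabla b=0 .
\end{align*}
\end{proposition}

\begin{proof}
Let $s_1,s_2$ be the singular values, with respect to $g_1$ and $g_2$, of any orientation-preserving diffeomorphism. On its graph,
\begin{align*}
d\mu_f=e^w\sqrt{(s_1+s_2)^2+(1-s_1s_2)^2}\;\omega_1,\qquad \tr b\;d\hat A_1=e^w(s_1+s_2)\,\omega_1 .
\end{align*}
So $\Vol_f$ and $\cE$ agree to first order at each $\varphi\in\cS$, and (1) says that $\varphi$ is a critical point of $\cE$ among all maps.

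A skew endomorphism is orthogonal to $b$. Hence the variation of $\tr b$ along a vector field $Y$ over $\varphi$ is $\langle R,\nabla Y\rangle$, and (1) means $\operatorname{div}R=0$. Since $R$ is an oriented isometry, $\nabla R=\gamma\otimes J_2R$ for a real $1$-form $\gamma$. Then $\operatorname{div}R=J_2R\gamma^\sharp$, so (1) and (2) both mean $\gamma=0$. Finally,
\begin{align*}
0=d^\nabla(d\varphi)=\gamma\wedge J_2Rb+R\,d^\nabla b .
\end{align*}
As $J_2Rb$ is invertible, (3) is also equivalent to $\gamma=0$.
\end{proof}

\subsection{The Jacobian of the projections}
Let $L=L_\varphi$ be a Lagrangian graph with second fundamental form $B$, and let $e_1,e_2$ be an oriented orthonormal frame of $L$. The tensor $h_{ijk}=\langle B(e_i,e_j),Je_k\rangle$ is totally symmetric. We write $H=H_kJe_k$ and $K=K_kJe_k$, summing over repeated indices. Define a smooth function and a smooth $2$-tensor on $L$ by
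\begin{align*}
\eta=\omega'(e_1,e_2),\qquad Q_{1j}=\omega'(Je_j,e_2),\qquad Q_{2j}=\omega'(e_1,Je_j).
\end{align*}
We have $\omega_1|_L=\omega_2|_L=\frac12\eta\,d\mu$, and so
\begin{align}\label{inteta}
\int_L\eta\,d\mu=2A .
\end{align}

At a given point, the singular value decomposition of $d\varphi$ provides oriented orthonormal bases $x_1,x_2$ of $T\Sigma_1$ and $y_1,y_2$ of $T\Sigma_2$, and an angle $\vartheta\in(0,\pi/4]$, such that we may take
\begin{equation}\label{frame}
\begin{aligned}
e_1&=(\cos\vartheta\,x_1,\ \sin\vartheta\,y_1),& Je_1&=(\cos\vartheta\,x_2,\ -\sin\vartheta\,y_2),\\
e_2&=(\sin\vartheta\,x_2,\ \cos\vartheta\,y_2),& Je_2&=(-\sin\vartheta\,x_1,\ \cos\vartheta\,y_1).
\end{aligned}
\end{equation}
In this frame,
\begin{align*}
\eta=\omega'(Je_1,Je_2)=\sin2\vartheta,\qquad Q_{11}=Q_{22}=0,\qquad Q_{12}=Q_{21}=\cos2\vartheta .
\end{align*}
The singular values of $d\varphi$ are $\tan\vartheta$ and $\cot\vartheta$. Thus $0<\eta\le1$, and a positive lower bound for $\eta$ is the same as an upper bound for $|d\varphi|$.

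\begin{lemma}\label{identities}
Put $\bar\kappa=(\kappa_1+\kappa_2)/2$ and $\Theta=C-\eta^2\bar\kappa+\Hess w(e_i,e_i)$, where the Hessian is taken in $M$. Then
\begin{align}
\nabla_k\eta&=Q_{ij}h_{ijk},\qquad \nabla_kQ_{ij}=-\eta\,(2h_{ijk}-H_k\delta_{ij}),\label{first}\\
\Delta\eta&=Q_{ij}\nabla_iH_j-\eta\,\big(2|B|^2-|H|^2+(1-\eta^2)\bar\kappa\big),\label{lap}\\
\Delta_f\eta&=Q_{ij}\nabla_iK_j-\eta\,\big(2|B|^2-|H|^2+\Theta\big).\label{flap}
\end{align}
\end{lemma}

\begin{proof}
Extend \eqref{frame} to a frame with $\nabla e_i=0$ at the point. There we have $\Nab_ke_i=h_{kil}Je_l$ and $\Nab_kJe_i=-h_{kil}e_l$. Since $\omega'$ is parallel, this gives the formula for $\nabla\eta$, together with
\begin{align*}
\nabla_kQ_{11}=-\nabla_kQ_{22}=\eta\,(h_{k22}-h_{k11}),\qquad \nabla_kQ_{12}=\nabla_kQ_{21}=-2\eta\,h_{k12}.
\end{align*}
This proves \eqref{first}. The Codazzi equation reads $\nabla_kh_{ijk}=\nabla_iH_j+\langle\oR(e_k,e_i)e_k,Je_j\rangle$. The curvature of the product metric satisfies $\oR(e_1,e_2)=-\frac{\eta}{2}(\kappa_1J_1,\kappa_2J_2)$. By \eqref{frame},
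\begin{align*}
Q_{ij}\langle\oR(e_k,e_i)e_k,Je_j\rangle
&=\cos2\vartheta\,\big(\langle\oR(e_1,e_2)e_1,Je_1\rangle-\langle\oR(e_1,e_2)e_2,Je_2\rangle\big)\\
&=-\eta\,(1-\eta^2)\bar\kappa .
\end{align*}
Taking the divergence of $\nabla\eta$ in \eqref{first}, we obtain \eqref{lap}.

Next, $K_j=H_j-\langle\Nab w,Je_j\rangle$ implies
\begin{align}\label{QK}
Q_{ij}\nabla_iK_j=Q_{ij}\nabla_iH_j+\langle\nabla w,\nabla\eta\rangle-Q_{ij}\Hess w(e_i,Je_j).
\end{align}
The Hessian of $w=w_1+w_2$ has no mixed terms. Put
\begin{align*}
D=\Hess w_1(x_1,x_1)-\Hess w_1(x_2,x_2)-\Hess w_2(y_1,y_1)+\Hess w_2(y_2,y_2).
\end{align*}
Then \eqref{frame} and \eqref{wa} give
\begin{align*}
-Q_{ij}\Hess w(e_i,Je_j)=\tfrac12\eta D\cos2\vartheta,\qquad \Hess w(e_i,e_i)=\bar\kappa-C+\tfrac12D\cos2\vartheta .
\end{align*}
Substituting these in \eqref{QK} and using \eqref{lap}, we obtain \eqref{flap}.
\end{proof}

Note that $|\Theta|\le c$, independently of $\varphi$. We record some algebraic facts. In the frame \eqref{frame}, put $q=h_{112}^2+h_{122}^2$. We have $|B|^2=h_{111}^2+h_{222}^2+3q$, $H_1=h_{111}+h_{122}$ and $H_2=h_{222}+h_{112}$. It follows that
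\begin{gather}
|\nabla\eta|^2=4(1-\eta^2)\,q,\qquad 2|B|^2-|H|^2\ge\tfrac23|B|^2\ge2q,\label{alg1}\\
|B|^2\le2|H|^2+5q,\qquad |B|^2-|H|^2\ge-2|H|\sqrt q .\label{alg2}
\end{gather}
The last inequality comes from $|B|^2-|H|^2=4q-2H_1h_{122}-2H_2h_{112}$.

The next estimate extends Weyl's bound for the mean curvature of a convex surface.

\begin{proposition}\label{apriori}
If $C>0$, then $\eta\ge1/c$ on every $f$-minimal Lagrangian graph. In particular, $V$ is bounded on $\cM$.
\end{proposition}

\begin{proof}
Since $H=(\Nab w)^\perp$, we have $|H|\le c$ and $\Delta w=\Hess w(e_i,e_i)+|H|^2$. With $u=\log\eta+w$, equation \eqref{flap} becomes
\begin{align*}
-\Delta u-\langle\nabla\log\eta,\nabla u\rangle=2(|B|^2-|H|^2)+C-\eta^2\bar\kappa .
\end{align*}
At a minimum point of $u$, the left side is nonpositive and $\nabla\eta=-\eta\nabla w$. If $\eta\le1/2$ there, then $\sqrt q\le c\eta$ by \eqref{alg1}, and \eqref{alg2} gives $C\le c\eta$. In either case $\min u\ge-c$. The bound for $V$ follows from \eqref{inteta}.
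\end{proof}

\section{Examples: Gauss maps of convex surfaces}\label{gauss}
In this section, $\hat g_1$ is a positively curved metric on a sphere $\Sigma_1$, and $(\Sigma_2,\hat g_2)$ is the unit sphere $S^2\subset\R^3$ with area form $d\sigma$. We use \eqref{dictionary}, so that $C=1$ and $w_2=0$. Closed convex surfaces are oriented by their outward normal. Let $\nu_1,\nu_2,\nu_3$ be the coordinate functions of $S^2$, regarded also as functions on $M$.

\begin{proposition}\label{gaussmap}
A map $\nu:\Sigma_1\to S^2$ belongs to $\cM$ if and only if it is the Gauss map of an orientation-preserving isometric embedding of $(\Sigma_1,\hat g_1)$ as a convex surface in $\R^3$. In this case $V(\nu)=\int(k_1+k_2)\,d\hat A_1$.
\end{proposition}

\begin{proof}
Let $\nu\in\cM$, write $d\nu=R\circ b$, and regard $R$ as an $\R^3$-valued $1$-form. The part of $dR$ tangent to $S^2$ vanishes because $\nabla R=0$. The normal part is
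\begin{align*}
\langle dR(Y,Z),\nu\rangle=-\langle RZ,RbY\rangle+\langle RY,RbZ\rangle=0 .
\end{align*}
Hence $R=dX$, where $X$ is an isometric immersion with Gauss map $\nu$ and shape operator $b>0$. By Hadamard's theorem, $X$ is a convex embedding. Conversely, a Gauss map lies in $\cS$ by the Gauss equation, and in $\cM$ by the Codazzi equation and Proposition \ref{codazzi}. The same proposition gives the value of $V$.
\end{proof}

The stability of these examples turns out to be the infinitesimal form of Minkowski's inequality for mixed volumes.

\begin{proposition}\label{spectrum}
For $\nu\in\cM$, the eigenvalues of $-\Delta_f$ on $L_\nu$ satisfy
\begin{align*}
0=\lambda_0<\lambda_1=\lambda_2=\lambda_3=1<\lambda_4,
\end{align*}
and the eigenspace of $1$ is spanned by $\nu_1,\nu_2,\nu_3$. In particular, $L_\nu$ is Hamiltonian $f$-stable.
\end{proposition}

\begin{proof}
By the Cayley--Hamilton theorem, the induced metric of $L_\nu$ is
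\begin{align*}
\hat g_1\big((\det b+b^2)\,\cdot,\cdot\big)=(\tr b)\,\hat g_1(b\,\cdot,\cdot).
\end{align*}
Identify $L_\nu$ with $S^2$ by the projection. For $u\in C^\infty(S^2)$, put $W_u=\nabla^2u+uI$, using the round metric. Let $h>0$ be the support function of the convex surface with respect to an interior point. Then $W_h=Rb^{-1}R^{-1}$ and $d\sigma=\det b\;d\hat A_1$. Therefore
\begin{align*}
\int|\nabla u|^2d\mu_f=\int_{S^2}\langle(\cof W_h)\nabla u,\nabla u\rangle\,d\sigma,\qquad d\mu_f=\tr W_h\,d\sigma .
\end{align*}
Since $\cof W_h$ is divergence-free, we obtain
\begin{align}\label{hilbert}
\Delta_fu+u=\frac{\tr\big((\cof W_h)W_u\big)}{\tr W_h}.
\end{align}

The rest is Hilbert's argument \cite[Chapter XIX]{Hil}. Suppose that \eqref{hilbert} vanishes. Then $W_u$ is trace-free with respect to a positive definite form, so $\det W_u\le0$, with equality only where $W_u=0$. By the symmetry of mixed volumes,
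\begin{align*}
2\int h\det W_u\,d\sigma=\int u\,\tr\big((\cof W_h)W_u\big)\,d\sigma=0 .
\end{align*}
So $W_u=0$, which means that $u$ is linear. The same holds with $h$ replaced by $(1-s)+sh$ for $s\in[0,1]$. Along this path the eigenvalue $1$ has constant multiplicity three, so the number of smaller eigenvalues is constant. At $s=0$ the operator is half of the round Laplacian, and this number is one.
\end{proof}

\section{Generalized Lagrangian mean curvature flow}
We return to the general setting of Section \ref{weight}. For a Lagrangian $L$, put
\begin{align*}
E(L)=\int_L|K|^2d\mu_f .
\end{align*}

\subsection{Basic properties}
We use the following facts from \cite{Beh} and \cite[Sections 4 and 5]{KK}. Statement (4) is the derivative estimate of \cite[Section 5.3]{KK} after parabolic rescaling.

\begin{proposition}\label{facts}
For a closed Lagrangian $L_0$, equation \eqref{glmcf} has a unique maximal smooth solution $L_t$, $t\in[0,T)$, and each $L_t$ is Lagrangian. Moreover:
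\begin{enumerate}
\item If $T<\infty$, then $|B|$ is unbounded.
\item $\p_t\,d\mu_f=-|K|^2d\mu_f$ and $\p_t\alpha_K=-d\delta_f\alpha_K+C\alpha_K$.
\item $(\p_t-\Delta)|B|^2\le-|\nabla B|^2+c(|B|^4+1)$.
\item If $\Lambda\ge1$ and $|B|\le2\Lambda$ during $[t-\Lambda^{-2},t]$, then $|\nabla^mB|\le c_m\Lambda^{m+1}$ at time $t$ for every $m$.
\end{enumerate}
\end{proposition}

By (2) and the evolution of the induced metric, we have
\begin{gather}
\frac{d}{dt}\Vol_f(L_t)=-E(L_t),\label{dV}\\
\Big|\frac{dE}{dt}+2\int|\delta_f\alpha_K|^2d\mu_f-2CE\Big|\le c\max_{L_t}\big(|B||K|+|K|^2\big)\,E .\label{dE}
\end{gather}

\subsection{Long-time existence}

\begin{proposition}\label{long}
Let $\varphi_0\in\cS$. The GLMCF starting from $L_{\varphi_0}$ exists for all $t\ge0$, and $L_t=L_{\varphi_t}$ with $\varphi_t\in\cS$.
\end{proposition}

\begin{proof}
Since $\omega'$ is parallel,
\begin{align*}
\p_t\eta=\omega'(\nabla^\perp_1K,e_2)+\omega'(e_1,\nabla^\perp_2K)=Q_{ij}\nabla_iK_j .
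\end{align*}
By \eqref{flap} and \eqref{alg1}, as long as $L_t$ is a graph we have
\begin{align}\label{etaflow}
(\p_t-\Delta_f)\eta\ge\eta\,\big(\tfrac23|B|^2-c\big).
\end{align}
The maximum principle gives $\eta\ge e^{-ct}\min_{L_0}\eta$. Hence both projections of $L_t$ remain local diffeomorphisms of degree one, and $L_t$ is a Lagrangian graph for all $t<T$.

Suppose that $T<\infty$. Then $\eta\ge\eta_0>0$ on $[0,T)$. Choose $t_j\to T$ and $p_j$ such that
\begin{align*}
\Lambda_j:=|B|(p_j,t_j)=\max_{t\le t_j}\max_{L_t}|B|\to\infty .
\end{align*}
Rescale parabolically by $\Lambda_j$ about $(p_j,t_j)$, using normal coordinates on the two factors. The maps $\varphi_t$ are uniformly Lipschitz. By Proposition \ref{facts} (4), a subsequence converges locally smoothly to a mean curvature flow $N_t\subset\R^2\times\R^2$, $t\le0$, of entire uniformly Lipschitz graphs. It passes through the origin at time $0$, all derivatives of its curvature are bounded, and
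\begin{align*}
|B|\le1,\qquad |B|(0,0)=1,\qquad (\p_t-\Delta)\eta\ge\tfrac23\eta_0|B|^2 .
\end{align*}

Let $G=(-4\pi t)^{-1}e^{|z|^2/4t}$ and $\mathcal G(t)=\int_{N_t}G$. By Huisken's monotonicity formula \cite{Hui,EH}, $\mathcal G$ is non-increasing and
\begin{align*}
\frac{d}{dt}\int_{N_t}(1-\eta)\,G\le-\frac23\eta_0\int_{N_t}|B|^2G .
\end{align*}
The function $\mathcal G$ is bounded by the Lipschitz estimate, and $\mathcal G(t)\to1$ as $t\to0$. So $\int_{-\infty}^{-1}\int_{N_t}|B|^2G\,dt<\infty$, and there are $s_k\to-\infty$ with $|s_k|\int_{N_{s_k}}|B|^2G\to0$.

Write $|s_k|^{-1/2}N_{s_k}$ as the graph of $u_k$. Its Gaussian area is $\mathcal G(s_k)\ge1$, so $u_k(0)$ is bounded. It follows that $D^2u_k\to0$ in $L^2_{\rm loc}$. Hence a subsequence of $u_k$ converges to an affine map, locally uniformly and with gradients converging almost everywhere. A plane has Gaussian area at most $1$, so dominated convergence gives $\mathcal G\equiv1$. By the equality case of the monotonicity formula, $N_t=\sqrt{-t}\,N_{-1}$. Since $|B|\le1$ as $t\to0$, the flow is flat. This contradicts $|B|(0,0)=1$.
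\end{proof}

The maps $\varphi_t$ solve the quasilinear strictly parabolic system
\begin{align}\label{mapflow}
\p_t\varphi_t=d\pi_2(K)-d\varphi_t\big(d\pi_1(K)\big),
\end{align}
where $\pi_a:M\to\Sigma_a$ are the projections. By continuous dependence on the initial data, $\Phi_t(\varphi_0)=\varphi_t$ defines a continuous semiflow on $\cS$.

\section{Estimates under GLMCF}
The lower bound for $\eta$ obtained above tends to zero as $t\to\infty$. The estimates of this section use only the sign of $\eta$.

Let $D_r(z)$ be the ball in $\R^N$ with center $z$ and radius $r$. Fix a smooth function $\zeta:\R^N\to[0,1]$ which is supported in $D_1(0)$ and equals $1$ on $D_{1/2}(0)$. Put $\zeta_{z,r}=\zeta((\,\cdot-z)/r)$, and measure the concentration of curvature by
\begin{align*}
\Gamma_r(L)=\sup_{z\in\R^N}\int_L\zeta_{z,r}^2|B|^2d\mu .
\end{align*}
This quantity is continuous in time along a smooth flow. By a covering argument, $\int_{L\cap D_r(z)}|B|^2\le c\,\Gamma_r(L)$. In this section, integrals are taken with respect to $d\mu$, which is comparable to $d\mu_f$.

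\subsection{Non-concentration of curvature}
The following lemma is the key step. The function $\log(1+\eta)$ is suggested by Chern's proof of the Bernstein theorem \cite{Che}.

\begin{lemma}\label{cacc}
For every Lagrangian graph $L$ and every Lipschitz function $\psi$ on $L$,
\begin{align*}
\int_L\psi^2|B|^2\le c\int_L\big(\psi^2|K|^2+\psi^2+|\nabla\psi|^2\big).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{lap}, \eqref{alg1} and \eqref{alg2},
\begin{align*}
-\Delta\log(1+\eta)+\frac{Q_{ij}\nabla_iH_j}{1+\eta}+c
&\ge\frac{\eta\,(2|B|^2-|H|^2)}{1+\eta}+\frac{|\nabla\eta|^2}{(1+\eta)^2}\\
&\ge\frac{2\eta+4(1-\eta)}{1+\eta}\,q\ \ge\ q\ \ge\ \frac{|B|^2-2|H|^2}{5}.
\end{align*}
The two ends of this chain do not depend on the frame. By \eqref{first}, the covariant derivatives of $\log(1+\eta)$ and of $Q/(1+\eta)$ are bounded by $c|B|$. Multiplying by $\psi^2$ and integrating by parts, we get
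\begin{align*}
\int\psi^2|B|^2\le c\int\big(|\psi||\nabla\psi||B|+\psi^2|H||B|+\psi^2|H|^2+\psi^2\big).
\end{align*}
The lemma follows from Young's inequality and $|H|\le|K|+c$.
\end{proof}

\begin{lemma}\label{noconc}
For any $\epsilon,V_0>0$, there are $r,\delta_0\in(0,1)$ such that every Lagrangian graph with $\Vol_f(L)\le V_0$ and $E(L)\le\delta_0$ satisfies $\Gamma_r(L)\le\epsilon$.
\end{lemma}

\begin{proof}
For a closed surface in $\R^N$ with mean curvature vector $H_{\R^N}$, Simon's monotonicity formula \cite[Section 1]{Sim} gives $\mu(L\cap D_s(z))\le cs^2\int|H_{\R^N}|^2$ for all $z$ and $s$. In our case $|H_{\R^N}|\le|K|+c$. Thus, if $E(L)\le1$,
\begin{align*}
\mu(L\cap D_s(z))\le c(1+V_0)s^2 .
\end{align*}
Let $r\le1/4$. Let $\psi$ be equal to $1$ on $D_r(z)$, equal to $0$ outside $D_{\sqrt r}(z)$, and affine in $\log|\cdot-z|$ in between. Summing over dyadic annuli, we find $\int|\nabla\psi|^2\le c(1+V_0)/|\log r|$. By Lemma \ref{cacc},
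\begin{align*}
\int_{L\cap D_r(z)}|B|^2\le c\,\delta_0+c(1+V_0)\Big(r+\frac1{|\log r|}\Big).
\end{align*}
The right side is at most $\epsilon$ for small $r$ and $\delta_0$.
\end{proof}

\subsection{Local $L^2$ estimate}
Next, we show that curvature needs a definite time to concentrate. Arguments of this kind are due to Struwe \cite{Str} for the harmonic map flow and to Ecker \cite{Eck} for the mean curvature flow.

\begin{lemma}\label{local}
There are $\epsilon_0,c_0>0$ with the following property. Let $L_t$ be a GLMCF and $r\in(0,1)$. At any time when $\Gamma_r(L_t)\le\epsilon_0$, we have, for all $z$,
\begin{align*}
\frac{d}{dt}\int_{L_t}\zeta_{z,r}^2|B|^2\le c_0\big(r^{-2}+\Vol_f(L_t)\big).
\end{align*}
\end{lemma}

\begin{proof}
Write $\psi=\zeta_{z,r}$ and $m=\int_{L_t\cap D_r(z)}|B|^2\le c\epsilon_0$. We have $\p_t\,d\mu=-\langle H,K\rangle d\mu$, $|\p_t\psi|\le c|K|/r$ and $|K|\le c(|B|+1)$. Proposition \ref{facts} (3), integration by parts and Young's inequality give
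\begin{align}\label{loc1}
\frac{d}{dt}\int\psi^2|B|^2\le-\frac12\int\psi^2|\nabla B|^2+c\int\psi^2|B|^4+\frac{c\,m}{r^2}+c\Vol_f(L_t).
\end{align}
We apply the Michael--Simon inequality \cite{MS},
\begin{align*}
\int u^2\le c\Big(\int|\nabla u|+|H_{\R^N}||u|\Big)^2,
\end{align*}
to $u=\psi|B|^2$. With the Cauchy--Schwarz inequality, this yields
\begin{align*}
\int\psi^2|B|^4\le c\,m\int\psi^2\big(|\nabla B|^2+|B|^4\big)+\frac{c\,m^2}{r^2}.
\end{align*}
If $\epsilon_0$ is small, the sum of the first two terms on the right of \eqref{loc1} is therefore at most $c/r^2$.
\end{proof}

\subsection{Pointwise estimate and compactness}

\begin{proposition}\label{regularity}
For any $V_0>0$, there are $\delta,\Lambda_0>0$ such that the following holds. If $\varphi\in\cS$ satisfies
\begin{align*}
V(\varphi)\le V_0,\qquad V(\varphi)-V(\Phi_1\varphi)\le\delta,
\end{align*}
then the GLMCF starting from $L_\varphi$ has $|B|\le\Lambda_0$ for $t\in[\frac12,1]$.
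\end{proposition}

\begin{proof}
We first note that large curvature forces concentration. Suppose that $|B|(p,t)=\Lambda\ge1$ and that $|B|\le2\Lambda$ during $[t-\Lambda^{-2},t]$. Then $|\nabla B|\le c\Lambda^2$ at time $t$, and the second fundamental form of $L_t$ in $\R^N$ is bounded by $c\Lambda$. So there is a constant $\sigma_0\in(0,1)$ such that the intrinsic ball of radius $\sigma_0/\Lambda$ about $p$ has area at least $(\sigma_0/\Lambda)^2$, and $|B|\ge\Lambda/2$ on it. Consequently,
\begin{align}\label{quantum}
\Gamma_r(L_t)\ge\epsilon_1:=\sigma_0^2/4\qquad\text{whenever } r\ge2/\Lambda .
\end{align}

Put $\epsilon=\min\{\epsilon_0,\epsilon_1\}/3$, and take $r$ and $\delta_0$ from Lemma \ref{noconc}. Set
\begin{align*}
\tau=\min\Big\{\frac14,\ \frac{\epsilon}{c_0(r^{-2}+V_0)}\Big\},\qquad \delta=\tau\delta_0 .
\end{align*}
Let $t\in[\frac14,1]$. By \eqref{dV}, there is $s\in[t-\tau,t]$ with $E(L_s)\le\delta_0$, and then $\Gamma_r(L_s)\le\epsilon$. By Lemma \ref{local}, $\Gamma_r$ is at most $2\epsilon$ on any interval $[s,s']\subset[s,t]$ on which it is at most $\epsilon_0$. Since $2\epsilon<\epsilon_0$, continuity gives
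\begin{align}\label{small}
\Gamma_r(L_t)\le2\epsilon<\epsilon_1\qquad\text{for all } t\in[\tfrac14,1].
\end{align}

Now let $(t-\frac14)|B|^2$ attain its maximum over $t\in[\frac14,1]$ at $(p,t_*)$, and put $\Lambda=|B|(p,t_*)$. Suppose that this maximum exceeds $4/r^2$. Then $\Lambda>2/r$ and $\Lambda^{-2}<\frac12(t_*-\frac14)$. By maximality, $|B|^2\le2\Lambda^2$ during $[t_*-\Lambda^{-2},t_*]$. So \eqref{quantum} applies and contradicts \eqref{small}. Hence $|B|\le4/r$ for $t\in[\frac12,1]$.
\end{proof}

We obtain a substitute for the Palais--Smale condition.

\begin{corollary}\label{PS}
Let $\varphi^j\in\cS$ be a sequence such that $V(\varphi^j)$ is bounded and $V(\varphi^j)-V(\Phi_1\varphi^j)\to0$. Then a subsequence of $\Phi_1\varphi^j$ converges in $C^\infty$ to an element of $\cM$.
\end{corollary}

\begin{proof}
Let $L^j_t$ be the corresponding flows. By Propositions \ref{regularity} and \ref{facts} (4), $B$ and all its derivatives are bounded for $t\in[\frac34,1]$, uniformly for large $j$. By \eqref{dE}, the functions $t\mapsto E(L^j_t)$ are uniformly Lipschitz on this interval. Their integrals tend to zero by \eqref{dV}, so $E(L_1^j)\to0$.

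Immersions of a closed surface into a compact subset of $\R^N$, with uniform bounds on the area and on all derivatives of the second fundamental form, subconverge smoothly after reparametrization \cite{Lan,Bre}. Thus a subsequence of $L_1^j$ converges to a connected oriented immersed Lagrangian surface with $K=0$. On this surface $\eta\ge0$, and \eqref{inteta} and \eqref{flap} give
\begin{align*}
\int\eta\,d\mu=2A>0,\qquad \Delta_f\eta\le c\,\eta .
\end{align*}
By the strong maximum principle, $\eta>0$. So both projections of the limit are local diffeomorphisms of degree one. The limit is therefore a Lagrangian graph, and the maps $\Phi_1\varphi^j$ converge smoothly along the subsequence.
\end{proof}

\section{Convergence result I}
We can now prove the main theorem.

\begin{theorem}\label{main}
Let $(\Sigma_1,g_1)$ and $(\Sigma_2,g_2)$ be closed connected oriented Riemannian surfaces, and let $\varphi_0:\Sigma_1\to\Sigma_2$ be any diffeomorphism with $\varphi_0^*\omega_2=\omega_1$. Then the GLMCF starting from the graph of $\varphi_0$ exists for all time and consists of the graphs of maps $\varphi_t\in\cS$. The set $\{\varphi_t\}_{t\ge0}$ is relatively compact in $\cS$ for the $C^\infty$ topology, and every accumulation point as $t\to\infty$ has an $f$-minimal graph. If one accumulation point is isolated in $\cM$, then $\varphi_t$ converges to it.
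\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{long}. The function $V(\varphi_t)$ is positive and non-increasing. So for any $t_j\to\infty$, Corollary \ref{PS} applies to $\varphi^j=\varphi_{t_j-1}$, and a subsequence of $\varphi_{t_j}$ converges to an element of $\cM$. The last assertion holds because the set of accumulation points of a relatively compact orbit is connected.
\end{proof}

The flow can then be used as the deformation in critical point theory.

\begin{theorem}\label{four}
In the setting of Section \ref{weight}, the following hold.
\begin{enumerate}
\item The functional $V$ attains its minimum on each homotopy class of maps in $\cS$. The graph of a minimizer is $f$-minimal and Hamiltonian $f$-stable.
\item If $\Sigma_1$ and $\Sigma_2$ are spheres, then $\cM$ is compact and has at least four elements.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The flow preserves homotopy classes and decreases $V$. So a minimizing sequence satisfies the assumptions of Corollary \ref{PS}, and the resulting limit is a minimizer. Every minimizer is $f$-minimal by \eqref{dV}. Small Hamiltonian deformations of its graph are Lagrangian graphs in the same class, which gives the stability.

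(2) The elements of $\cM$ are fixed by the flow, so compactness follows from Proposition \ref{apriori} and Corollary \ref{PS}. For the lower bound we use the method of Lusternik and Schnirelmann.

Let $P\cong\R P^3$ be the manifold of tangent rays of $\Sigma_2$. Fix a tangent ray $v$ of $\Sigma_1$, and define $\ev:\cS\to P$ by $\ev(\varphi)=d\varphi(v)$. By Moser's theorem, $\Sigma_2$ carries an area-preserving action of $SO(3)$ which is conjugate to the standard one. Let $Z\subset\cS$ be an orbit of this group, acting by composition. Then $\ev|_Z$ is a homeomorphism onto $P$.

We may assume that $\cM$ is finite. Let $v_1>\dots>v_l$ be the values of $V$ on $\cM$, and let $U\subset P$ be a contractible open set containing $\ev(\cM)$. The function
\begin{align*}
\ell(\varphi)=\inf_{t\ge0}V(\Phi_t\varphi)
\end{align*}
is upper semicontinuous. By Theorem \ref{main}, it takes its values in $\{v_1,\dots,v_l\}$.

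Put $Z_1=Z$. Suppose that $Z_i\subset Z$ is compact and that $\ell\le v_i$ on $Z_i$. Then $A_i=Z_i\cap\{\ell=v_i\}$ is compact. By Dini's theorem, $V\circ\Phi_t\to v_i$ uniformly on $A_i$. We claim that $\ev(\Phi_{T_i}A_i)\subset U$ for some $T_i$. Otherwise there are $\varphi^j\in A_i$ and $t_j\to\infty$ with $\ev(\Phi_{t_j}\varphi^j)\notin U$, and this contradicts Corollary \ref{PS} for the sequence $\Phi_{t_j-1}\varphi^j$. Put
\begin{align*}
O_i=\{\varphi\in Z:\ev(\Phi_{T_i}\varphi)\in U\},\qquad Z_{i+1}=Z_i\setminus O_i .
\end{align*}
Then $O_i$ is open in $Z$, the set $Z_{i+1}$ is compact, and $\ell<v_i$ on $Z_{i+1}$.

By induction, $O_1,\dots,O_l$ cover $Z$. The homotopy $\ev\circ\Phi_t$, $0\le t\le T_i$, shows that each inclusion $O_i\subset Z\cong\R P^3$ is null-homotopic. The generator of $H^1(\R P^3;\mathbb Z_2)$ has nonzero cube, so $\R P^3$ cannot be covered by three such sets. Hence $l\ge4$.
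\end{proof}

Combining this with \eqref{dictionary} and Proposition \ref{codazzi}, we solve the Weyl problem for two metrics.

\begin{corollary}\label{twometric}
Let $\hat g_1,\hat g_2$ be smooth metrics of positive curvature on $S^2$. There are at least four orientation-preserving diffeomorphisms $\varphi$ of $S^2$ such that $\varphi^*\hat g_2=\hat g_1(b\,\cdot,b\,\cdot)$ for a positive self-adjoint Codazzi tensor $b$ of $\hat g_1$.
\end{corollary}

\section{Convergence result II}
The graphs produced by the min-max argument need not be stable. In the cases below, however, every $f$-minimal graph is stable, and the whole flow converges. The decay argument adapts those of Li \cite{Li} and of \cite{KK}, with Theorem \ref{main} taking the place of their smallness assumptions.

\begin{theorem}\label{exp}
In Theorem \ref{main}, assume that the surfaces have positive genus, or that they are spheres and $g_2$ has constant curvature. Then, for every $\varphi_0\in\cS$, the maps $\varphi_t$ converge exponentially fast in every $C^k$ norm. The graph of the limit is $f$-minimal and Hamiltonian $f$-stable.
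\end{theorem}

\begin{proof}
By Theorem \ref{main}, all derivatives of $\varphi_t$ are bounded and $\max|K|\to0$. We claim that there is $\beta>0$ such that
\begin{align}\label{gap}
\int|\delta_f\alpha_K|^2d\mu_f\ge(C+\beta)\int|\alpha_K|^2d\mu_f\qquad\text{for large } t .
\end{align}
If $C<0$, we take $\beta=-C$. If $C=0$, the class $[\alpha_K]$ is constant by Proposition \ref{facts} (2), and it vanishes because $K\to0$. Then \eqref{gap} holds since $\lambda_1$ has a positive lower bound on a compact family of graphs.

In the remaining case we may rescale so that $\Sigma_2$ is the unit sphere, and use the notation of Section \ref{gauss}. Write $\alpha_K=d\theta$ with $\int\theta\,d\mu_f=0$. The rotations of $S^2$ preserve $\Vol_f$, and they are generated by the Hamiltonians $\nu_1,\nu_2,\nu_3$. By the first variation formula,
\begin{align}\label{orth}
\int_{L_t}\langle\nabla\theta,\nabla\nu_i\rangle\,d\mu_f=0,\qquad i=1,2,3 .
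\end{align}
Suppose that \eqref{gap} fails for every $\beta>0$. Then there are $t_j\to\infty$ and functions $u_j$ on $L_{t_j}$ which have mean zero, satisfy \eqref{orth}, and obey
\begin{align*}
\int|\nabla u_j|^2d\mu_f=1,\qquad \int(\Delta_fu_j)^2d\mu_f\le1+\frac1j .
\end{align*}
After passing to a subsequence, $\varphi_{t_j}\to\nu\in\cM$ smoothly, and $u_j\to u$ weakly in $W^{2,2}$ and strongly in $W^{1,2}$. By \eqref{orth} and Proposition \ref{spectrum}, $u$ is orthogonal to the eigenspaces of $0$ and $1$ on $L_\nu$. Hence
\begin{align*}
1\ge\int(\Delta_fu)^2d\mu_f\ge\lambda_4\int|\nabla u|^2d\mu_f=\lambda_4>1 .
\end{align*}
This contradiction proves \eqref{gap}.

By \eqref{dE} and \eqref{gap}, $dE/dt\le-\beta E$ for large $t$. Interpolating with the uniform bounds on all derivatives, we see that $K$ decays exponentially in every $C^k$ norm. By \eqref{mapflow}, so does $\p_t\varphi_t$. The limit lies in $\cM$ by Theorem \ref{main}. It satisfies $\lambda_1\ge C$, trivially if $C\le0$ and by Proposition \ref{spectrum} otherwise.
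\end{proof}

Finally, we state the consequence for convex surfaces. The existence of the embedding below is the theorem of Nirenberg and Pogorelov, which has not been used in this paper.

\begin{corollary}\label{weylflow}
Let $\hat g$ be a smooth metric with curvature $\hat\kappa>0$ on an oriented sphere $\Sigma$. Let $\varphi:\Sigma\to S^2$ be any diffeomorphism with $\varphi^*d\sigma=\hat\kappa\,d\hat A$. Then the GLMCF associated with \eqref{dictionary} deforms $\varphi$ exponentially fast to the Gauss map of an isometric embedding $X:(\Sigma,\hat g)\to\R^3$. The principal curvatures of $X$ satisfy
\begin{align*}
\int_\Sigma(k_1+k_2)\,d\hat A\le\int_\Sigma\big(s_1(d\varphi)+s_2(d\varphi)\big)\,d\hat A ,
\end{align*}
where the singular values are taken with respect to $\hat g$ and the round metric. Equality holds if and only if $\varphi$ is itself the Gauss map of an isometric embedding.
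\end{corollary}

\begin{proof}
The convergence follows from Theorem \ref{exp} and Proposition \ref{gaussmap}. By Propositions \ref{codazzi} and \ref{gaussmap}, the two sides of the inequality are $\lim_{t\to\infty}V(\Phi_t\varphi)$ and $V(\varphi)$. By \eqref{dV}, their difference is $\int_0^\infty E(L_t)\,dt$, which vanishes exactly when $\varphi\in\cM$.
\end{proof}

By the rigidity theorem of Cohn-Vossen \cite{CV}, all isometric embeddings of $(\Sigma,\hat g)$ are congruent. Thus the left side does not depend on $\varphi$, and we obtain \eqref{total}.

\end{document}
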